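\documentclass{llncs}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newcommand{\vstar}{{\nu^*}}
\newcommand{\w}{{\bf w}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\Last}{\mathit{Last}}
\newcommand{\First}{\mathit{First}}
\newcommand{\inner}{\mathrm{int}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\head}[1]{\vspace{.1in}\noindent{\bf #1}}

\title{All-Pairs ALL Shortest Paths and Betweenness Centrality\\ with Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In the all pairs all shortest paths (APASP) problem, a directed $n$-vertex graph with positive real weights changes over time, and the shortest path dag of every vertex must be kept up to date. These dags yield all betweenness centrality (BC) scores. Nasre, Pontecorvi and Ramachandran solved the decremental case in amortized $O(\vstar^2\log n)$ time per vertex update, where at most $\vstar$ edges lie on the shortest paths through any one vertex. The later fully dynamic bounds are also amortized and quadratic in $\vstar$, and they require $\vstar$ to bound all induced subgraphs.

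We give a randomized fully dynamic algorithm for APASP and BC with \emph{worst-case} update time $\tO(\min\{n^{5/4}\vstar,\ n^{5/3}\vstar^{2/3}\})$, and with no assumption on subgraphs or on the number of updates. This is polynomially below the amortized bound $\vstar^2$ when $\vstar\ge n^{5/4+\epsilon}$, and it is truly subcubic when $\vstar\le n^{2-\epsilon}$. If the dags have in-degree at most $\Delta$, the worst-case time is $\tO(n^2\Delta)$. Among combinatorial algorithms, and under the 4-clique hypothesis, the second bound is optimal up to a factor $n^{o(1)}$ and the first up to a factor $n^{1/4+o(1)}$.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges and positive real edge weights $\w$, and let $d(s,t)$ be the distance from $s$ to $t$. The \emph{SP dag} of a vertex $s$ consists of the edges on shortest paths that start at $s$. The \emph{APASP} problem asks us to maintain all $n$ SP dags. An \emph{update} at a vertex $v$ changes the weights of the edges incident on $v$ in any way. A missing edge has weight $\infty$, so updates include insertions and deletions. An update that lowers no weight is \emph{decremental}. Throughout, $\vstar$ is an upper bound on the number of edges that lie on shortest paths containing any one vertex, and we take $n\le\vstar\le n^2$.

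Nasre, Pontecorvi and Ramachandran~\cite{NPR14b} (the `NPR' method) maintain APASP under decremental updates in amortized time $O(\vstar^2\log n)$. Their bound holds for sequences of $\Omega(m^*/\vstar)$ updates, where $m^*$ is the number of edges on shortest paths. It extends the method of Demetrescu and Italiano~\cite{DI04} for unique shortest paths. Pontecorvi and Ramachandran then obtained fully dynamic algorithms with amortized time $O(\vstar^2\log^3n)$~\cite{PR14} and, building on Thorup~\cite{Thorup04}, $O(\vstar^2\log^2n)$~\cite{PR15}. These need $\Omega(n)$ updates, and they need $\vstar$ to be a bound for every vertex-induced subgraph. For updates that only lower weights, $O(n\vstar)$ time suffices~\cite{NPR14a}.

Once deletions are allowed, none of these results guarantees that a given update is faster than recomputation by Brandes' $O(mn+n^2\log n)$ algorithm~\cite{Brandes01}. Worst-case bounds have been studied for distances alone~\cite{Thorup05,ACK17,PW20}, where the best published bound that we know is Mao's $\tO(n^{2.5})$~\cite{Mao24}. (The notation $\tO$ hides factors polylogarithmic in $n$.) In this paper we give worst-case bounds for APASP and for two related problems.

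\head{Betweenness Centrality (BC).}
Write $\sigma_{st}$ for the number of shortest paths from $s$ to $t$, and $\sigma_{st}(v)$ for the number of them that contain $v$. The score $BC(v)$ is the sum of $\sigma_{st}(v)/\sigma_{st}$ over all $s,t\ne v$ with $\sigma_{st}>0$~\cite{Freeman77}. From the SP dags one obtains all $\sigma_{st}$ and all scores in $O(n\vstar)$ time~\cite{Brandes01}. As in the work above, arithmetic operations have unit cost.

\head{Locally Shortest Paths (LSPs).}
A path is an LSP if all its proper subpaths are shortest. NPR group the LSPs with first edge $(x,a)$ and last edge $(b,y)$ into a \emph{tuple}, and store every tuple with its weight and its number of paths. One deletion can destroy $\Theta(\vstar^2)$ tuples; for example, delete the middle vertex of a complete layered graph with layers of sizes $n,k,1,k,n$. We therefore keep the tuples implicitly. A path $x\to a\leadsto b\to y$ is an LSP exactly when its middle part is shortest, $\w(x,a)+d(a,b)=d(x,b)$, and $d(a,b)+\w(b,y)=d(a,y)$. Its tuple then has $\sigma_{ab}$ paths. So the matrices $d$ and $\sigma$ give constant time access to any tuple, and this is the sense in which we maintain the LSPs.

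\head{Our Results.}
Our algorithm is Monte Carlo and combinatorial, and it takes $\tO(n^3)$ preprocessing time. Over any polynomially long sequence of updates, with high probability every output is exact and every update meets the stated time bound. The updates may depend on earlier outputs.

\begin{theorem}\label{th:main}
Under fully dynamic updates, all SP dags, all LSPs and all BC scores can be maintained with worst-case update time
\begin{enumerate}
\item[(i)] $\tO(\min\{n^{5/4}\,\vstar,\ n^{5/3}\,\vstar^{2/3}\})$, if the bound $\vstar$ is given in advance;
\item[(ii)] $\tO(n^{4/3}\,\vstar)$, if it is not.
\end{enumerate}
In both cases, the time bound for an update needs $\vstar$ to be valid only for the graph produced by that update.
\end{theorem}

For $s\ne t$ with $d(s,t)<\infty$, let
\[
\Last(s,t)=\{b: d(s,b)+\w(b,t)=d(s,t)\},\qquad
\First(s,t)=\{a: \w(s,a)+d(a,t)=d(s,t)\}.
\]
For other pairs both sets are empty. Thus $|\Last(s,t)|$ is the in-degree of $t$ in the SP dag of $s$. We obtain better bounds when these sets are uniformly small.

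\begin{theorem}\label{th:deg}
Let $\Delta\ge1$ be given. The worst-case update time in Theorem~\ref{th:main} can be replaced by
\begin{enumerate}
\item[(i)] $\tO(n^2\Delta)$, if the updated graph has $|\Last(s,t)|\le\Delta$ for all $s,t$;
\item[(ii)] $\tO(n\vstar\Delta)$, if it has $\min\{|\First(s,t)|,|\Last(s,t)|\}\le\Delta$ for all $s,t$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:geo}
On graphs with $O(1)$ shortest paths per vertex pair, fully dynamic APASP, LSPs and BC have worst-case update time $\tO(n^2)$.
\end{corollary}

The combinatorial 4-clique hypothesis (see~\cite{JX22}) states that no combinatorial algorithm detects a 4-clique in an $n$-vertex graph in time $O(n^{4-\epsilon})$, for any $\epsilon>0$.

\begin{theorem}\label{th:lb}
Let $0<\gamma\le1$, $\epsilon>0$ and $k=\lceil n^\gamma\rceil$. Consider graphs with $\vstar=O(nk)$ whose SP dags have in-degree $O(k)$. Under the combinatorial 4-clique hypothesis, no combinatorial algorithm maintains all BC scores on these graphs with preprocessing time $O((n^3k)^{1-\epsilon})$ and update time $O((n^2k)^{1-\epsilon})$. This holds for amortized fully dynamic time and for worst-case decremental time.
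\end{theorem}

\head{Discussion of the Parameters.}
Theorem~\ref{th:main} removes the amortization, the restriction to decremental updates, and the condition on the length of the sequence from the main theorem of~\cite{NPR14b}. For $\vstar\ge n^{5/4+\epsilon}$ it also lowers the bound. For instance, at $\vstar=n^{3/2}$ the amortized bounds in~\cite{NPR14b,PR14,PR15} are cubic, and our worst-case bound is $\tO(n^{8/3})$. For $\vstar=O(n)$ our bound is $\tO(n^{9/4})$. This is below the worst-case bound of~\cite{Mao24} for distances, but above the amortized bound of~\cite{NPR14b}.

By Theorem~\ref{th:lb}, the best one can hope for is about $n\vstar$. We reach $\tO(n\vstar)$ when the largest in-degree in a dag is $\tO(\vstar/n)$, and when Theorem~\ref{th:deg}(ii) applies with polylogarithmic $\Delta$. In general we fall short of it by the factor $\min\{n^{1/4},(n^2/\vstar)^{1/3}\}$.

\head{The Method.}
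We cover shortest paths by walks stored to and from \emph{hubs}, as in 2-hop labeling~\cite{CHKZ03}. From the work on worst-case distances~\cite{Thorup05,ACK17,PW20,Mao24} we take two ideas: no vertex should lie on many stored walks, and the structure should be rebuilt in the background at doubling time scales. That work limits the number of edges on a stored walk. We limit its total vertex \emph{cost} instead. Costs grow multiplicatively with load, and hubs are sampled from the increases in cost, in the manner of online set cover~\cite{AAABN09}. This takes the place of the uniform hitting sets of~\cite{UY91}.

The further difficulty in APASP is that one deletion can expose a great many ties. Each set $\Last(s,t)$ is a union of sets $\Last(x,t)$, and these can overlap heavily, so forming the unions can cost far more than their size. We build a structure with a parameter $\beta$ and update time $\tO(\beta n^2)$. It gives all distances, and it reports every dag edge except some that enter a vertex of in-degree above $\beta$ in the dag of one of only $\tO(n/\beta)$ special vertices. The remaining edges are few enough to be found by separating frequent from rare ones, in the spirit of~\cite{AYZ97}.

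\head{Roadmap.}
Section~\ref{sec:system} defines the hub system. Section~\ref{sec:alg} shows how to update it and how to extract the dags, and proves Theorems~\ref{th:main} and~\ref{th:deg}. The Appendix contains a static subroutine and the proof of Theorem~\ref{th:lb}.

\section{A System of Hubs}\label{sec:system}

Fix an integer $\beta$ with $1\le\beta<n$. Logarithms are to base 2. For a walk $P$, let $\w(P)$ be its weight, and let its \emph{interior} $\inner(P)$ be the set of vertices at positions other than the first and the last. We will use the following three facts, which are immediate from the definitions:
\begin{gather}
\textstyle\sum_t|\Last(s,t)|\le\vstar \text{ for each } s,\qquad \sum_s|\First(s,t)|\le\vstar \text{ for each } t,\label{eq:size}\\
\Last(x,t)\subseteq\Last(s,t)\ \text{ whenever } d(s,x)+d(x,t)=d(s,t)<\infty.\label{eq:sub}
\end{gather}

\head{Hubs and Labels.}
A \emph{hub system} for $G$ is a collection of hubs. A hub is located at a vertex, and it is either a \emph{base hub} or a \emph{center}. Several hubs may share a vertex, and we use the same letter for a hub and its vertex. A \emph{label} stores a walk of $G$ with at most $n$ edges, together with its weight. A label may also be \emph{void}, with weight $\infty$ and empty interior. A hub $h$ has the following labels.
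\begin{itemize}
\item For each $s\ne h$, an \emph{in-label} $I_h(s)$, which is a walk from $s$ to $h$.
\item If $h$ is a center, for each $t\neq h$, an \emph{out-label} $O_h(t)$, which is a walk from $h$ to $t$.
\item For each $t\ne h$, a \emph{list} $\Lambda_h(t)$ of labels, called \emph{entries}, indexed by distinct vertices $b\ne t$. Entry $b$ is a walk from $h$ to $t$ with last edge $(b,t)$. The list of a center has exactly $\beta$ entries. The list of a base hub has one entry, with index $h$, which holds the edge $(h,t)$ if that edge exists.
\end{itemize}
We call $s$ or $t$ the \emph{far end} of the label.

\head{Size and Load.}
An in-label of a center has \emph{size} $\beta$, and every other label has size 1. So the labels of one hub have total size at most $3\beta n$. The \emph{load} of a vertex $v$ is the total size of the labels that have $v$ in their interior.

\head{Data Structures.}
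For each pair $s\ne t$ we keep a balanced search tree $T(s,t)$. For each hub $h\notin\{s,t\}$ and each entry $Q$ of $\Lambda_h(t)$, with index $b$, it contains the key
\[
\big(\w(I_h(s))+\w(Q),\ b,\ h\big).
\]
Keys are ordered lexicographically. For each vertex $v$ we also keep the set of labels with $v$ in their interior. A label of size $z$ takes part in at most $zn$ keys, so it can be written or removed in $\tO(zn)$ time. Everything is stored in search trees made persistent by path copying~\cite{DSST89}. Hence deriving a new system from an old one leaves the old one intact.

\head{Paths of Small Cost.}
For vertex costs $p$ and a set or path $Q$, let $p(Q)$ be the total cost of the vertices of $Q$. Labels are computed by the following subroutine.

\begin{lemma}\label{lem:cheap}
Let a digraph on $k$ vertices have positive edge weights, vertex costs $p(v)\ge0$, and start values $f(v)\in\mathbb{R}\cup\{\infty\}$. Define the value of a path to be its weight plus the start value of its first vertex. In deterministic time $\tO(k^2)$ we can compute, for every vertex $v$, a path $Q_v$ ending at $v$ (possibly void, with value $\infty$) such that $p(Q_v)\le4\log k+10$, and the value of $Q_v$ is at most the value of every path $P$ that ends at $v$ and has $p(P)\le1$.
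\end{lemma}

Fast approximation algorithms for restricted shortest paths in digraphs are given in~\cite{ABK25,Ash26}. We need a form that is exact for real weights, and we prove it directly in Section~\ref{app:cheap} of the Appendix.

\section{Fully Dynamic Algorithm}\label{sec:alg}

Hub systems are produced by two kinds of calls. The call build$(G)$ makes a system for $G$ from scratch. The call extend$(\cS,G,U)$ is given a system $\cS$ for an earlier graph and the nonempty set $U$ of vertices updated since then, and it makes a system for $G$. Thus every system comes from a \emph{chain} of calls, namely one build followed by some extends. All our chains will have length $O(\log n)$.

\subsection{The Build and Extend Procedures}\label{sec:extend}

Each call starts by forming a sequence of \emph{jobs}. In build, a job creates base hubs at $\beta$ vertices, and $\lceil n/\beta\rceil$ jobs give one base hub to every vertex.

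In extend, we first remove the hubs located in $U$. The other hubs of $\cS$ are \emph{old}. A label of an old hub is \emph{invalid} if its far end or one of its interior vertices is in $U$. The remaining labels contain no vertex of $U$, so they are walks of $G$ with unchanged weights. There is one job for each $u\in U$, which creates a center at $u$. After these come jobs that are \emph{batches} of old hubs. We put the old hubs into batches one at a time, and close a batch when its invalid labels reach total size $3\beta n$.

All labels of a newly created hub count as invalid. Hence the invalid labels of any job have total size at most $6\beta n$.

Both calls then run Algorithm~\ref{alg:rounds}, which has one round per job. A call creates at most one center at any vertex, and it ignores further requests to do so. The parameters are
\[
q=\lceil C\log n\rceil,\qquad \alpha=4\log n+12,\qquad \tau=3\beta n(q+2)\alpha,
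\]
where $C$ is a large constant. The labels written in one round have total size at most $\tau/\alpha$. In particular $\ell_i(v)\le\tau$ in Step~\ref{st:load}, so $p_{i}\le p_{i+1}\le2p_i$ for $i\ge1$.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\STATE $p_0(v)\leftarrow0$ and $p_1(v)\leftarrow1/n$ for all $v$
\FOR{$i=1,2,\ldots,$ number of jobs}
\STATE let $Z_i$ be the set of vertices at which this call created centers in rounds before $i$
\STATE {\bf if} $p_i(V)-p_{i-1}(V)>1$ {\bf then} abort
\STATE draw $q$ independent samples, each equal to $v$ with probability $p_i(v)-p_{i-1}(v)$, and empty with the remaining probability
\STATE create a center at each sampled vertex, and create the hubs requested by job $i$
\STATE call repair$(h,Z_i,p_i)$ for each hub $h$ just created and each old hub $h$ in job $i$
\STATE for all $v$, let $\ell_i(v)$ be the total size of the labels written in this round with $v$ in their interior \label{st:load}
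\STATE $p_{i+1}(v)\leftarrow p_i(v)\,(1+\ell_i(v)/\tau)$ for all $v$
\ENDFOR
\end{algorithmic}
\caption{the rounds of build and extend}
\label{alg:rounds}
\end{algorithm}

\subsection{The Repair Procedure}\label{sec:repair}

The procedure repair$(h,Z,p)$ replaces the invalid labels of $h$. We describe it first for the out-labels and lists of a center. Let $W=V\setminus(Z\cup\{h\})$. If $h$ is old then $U\subseteq Z$, because the jobs for $U$ precede the batches.

\head{Tentative Walks.}
Call $u\in W$ \emph{damaged} if $h$ is new or the interior of $O_h(u)$ meets $Z$, and let $D$ be the set of damaged vertices. We compute a tentative walk $\pi(u)$ from $h$ to each vertex $u$.
\begin{itemize}
\item $\pi(h)$ is the trivial walk, and $\pi(u)$ is void for $u\in Z\setminus\{h\}$.
\item For $u\in W\setminus D$, let $\pi(u)=O_h(u)$. This label is not invalid, since $U\subseteq Z$.
\item For $u\in D$, let $f(u)$ be the minimum of $\w(\pi(y))+\w(y,u)$ over $y\in\{h\}\cup(W\setminus D)$. Apply Lemma~\ref{lem:cheap} to $G[D]$ with costs $p$ and start values $f$. Let $\pi(u)$ be $Q_u$, preceded by the walk that attains the start value of the first vertex of $Q_u$.
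\end{itemize}
For $b\ne t$, the \emph{candidate} $\pi(b,t)$ is $\pi(b)$ followed by the edge $(b,t)$, and it is void if either part is missing. When we write a candidate into a label we first remove any cycles from $\pi(b)$, which does not increase its weight.

The tentative walks are discarded afterwards. In particular, a label that meets $Z$ but is not invalid stays as it is. This keeps the number of labels written independent of the number of centers sampled.

\head{Rewriting the Labels.}
An invalid out-label $O_h(t)$ becomes the lightest candidate $\pi(b,t)$. If $h$ is new or $t\in U$, the list $\Lambda_h(t)$ becomes the $\beta$ lightest candidates $\pi(b,t)$. Any other list $\Lambda_h(t)$ that has an invalid entry is changed as follows. Let $\theta$ be the largest weight stored in it, counting the invalid entries.
\begin{enumerate}
\item Replace each invalid entry $b$ by $\pi(b,t)$ if $\w(\pi(b,t))\le\theta$, and drop it otherwise.
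\item Fill the list up to $\beta$ entries with the lightest candidates whose indices are not in the list.
\end{enumerate}
In-labels, of both kinds of hubs, are repaired in the same way as out-labels, with all edges reversed. An invalid entry of a base hub $h$ is reset to the current edge $(h,t)$.

The procedure takes $\tO(n)$ time, plus $\tO(n)$ for each damaged vertex (as $|D|^2\le n|D|$), plus $\tO(n)$ for each unit of size of the invalid labels.

\subsubsection{Correctness and Complexity.}
We say that a set $Q\subseteq V$ is \emph{guarded} in a call if $p_i(Q)\le1$ for every executed round $i$ with $Q\cap Z_i=\emptyset$.

\begin{lemma}\label{lem:guard}
A set $Q$ that is independent of the random choices of a call is guarded in that call with probability at least $1-e^{-q/2}$.
\end{lemma}
\begin{proof}
Let $Y_i=e^{q\,p_i(Q)}$ if no sample of rounds $1,\ldots,i$ lies in $Q$, and let $Y_i=0$ otherwise. The sequence starts with $Y_0=1$, and we freeze it when the call ends or aborts. The costs $p_i$ are determined before the samples of round $i$ are drawn, and these samples all miss $Q$ with probability at most $e^{-q(p_i(Q)-p_{i-1}(Q))}$. So $(Y_i)$ is a nonnegative supermartingale, and it ever reaches $e^{q/2}$ with probability at most $e^{-q/2}$.

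Suppose that it does not, and let $Q\cap Z_i=\emptyset$. If $i\ge2$ then $p_{i-1}(Q)<1/2$, and hence $p_i(Q)<1$. If $i=1$ then $p_1(Q)\le p_1(V)=1$. \qed
\end{proof}

A call is \emph{good} if all singletons are guarded in it and, in the case of extend, so are the interiors of all labels of $\cS$. These are polynomially many sets, and they are fixed before the call starts. So a call is good with high probability.

\begin{lemma}\label{lem:load}
A good call does not abort, and it adds at most $\tau\log(2n)$ to the load of any vertex.
\end{lemma}
\begin{proof}
The interior of a label written in round $i$ avoids $Z_i$. It is contained in the union of at most three sets: the interior of a label of $\cS$ that avoids $Z_i$, the far end of that label, which is also outside $Z_i$, and a path given by Lemma~\ref{lem:cheap}. The first two have $p_i$-cost at most 1 each, because the call is good. So the interior has $p_i$-cost at most $\alpha$. Summing over the labels $Q$ written in the round, we get
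\[
p_{i+1}(V)-p_i(V)=\frac1\tau\sum_v p_i(v)\,\ell_i(v)=\frac1\tau\sum_Q \mathrm{size}(Q)\,p_i(\inner(Q))\le\frac1\tau\cdot\frac\tau\alpha\cdot\alpha=1 .
\]
Also $p_1(V)-p_0(V)=1$, so the call does not abort.

Let $i$ be the last round with $\ell_i(v)>0$. Then $v\notin Z_i$, so $p_i(v)\le1$ and $p_{i+1}(v)\le2$. Since $1+x\ge2^x$ for $0\le x\le 1$, we have $p_{i+1}(v)\ge\frac1n\,2^{\sum_j\ell_j(v)/\tau}$. Therefore $\sum_j\ell_j(v)\le\tau\log(2n)$. \qed
\end{proof}

\begin{lemma}\label{lem:time}
In a chain of $O(\log n)$ good calls, build takes $\tO(n^3)$ time and creates $\tO(n/\beta)$ centers. Each call extend$(\cS,G,U)$ takes $\tO(|U|\beta n^2)$ time and creates $\tO(|U|)$ centers.
\end{lemma}
\begin{proof}
Creating or removing a hub takes $\tO(n^2)$ time for a base hub and $\tO(\beta n^2)$ time for a center. Build has $\lceil n/\beta\rceil$ rounds, so its bounds follow.

Now consider extend. Each vertex carries $O(\log n)$ hubs of $\cS$, and by Lemma~\ref{lem:load} it has load $\tO(\beta n)$ in $\cS$. So for each $u\in U$, the labels with far end $u$ and the labels with $u$ in their interior have total size $\tO(\beta n)$. Hence the invalid labels of old hubs have total size $\tO(|U|\beta n)$. It follows that there are $\tO(|U|)$ jobs and $\tO(|U|)$ new centers. Creating these centers and removing the hubs in $U$ takes $\tO(|U|\beta n^2)$ time.

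When a vertex $v$ joins $Z_i$, we mark the labels of $\cS$ that have $v$ in their interior. This makes $\tO(|U|\beta n)$ marks in all. Each old hub is repaired once, and its damaged vertices correspond to distinct marked labels. There are $\tO(n)$ old hubs, so their repairs take $\tO(n^2+|U|\beta n^2)$ time in total. \qed
\end{proof}

We now turn to what the labels guarantee. Let $h$ be a hub of a system for $G$, and let $P$ be a path of $G$ that starts or ends at $h$. We call $P$ \emph{admissible} for $h$ if every invocation repair$(h,Z,p)$ in the chain of the system had $\inner(P)\cap Z=\emptyset$ and $p(\inner(P))\le1$.

\begin{invariant}\label{inv:labels}
Let $P$ be admissible for $h$, with at least one edge.
\begin{enumerate}
\item[(a)] If $P$ goes from $s$ to $h$, then $\w(I_h(s))\le\w(P)$. If $h$ is a center and $P$ goes from $h$ to $t$, then $\w(O_h(t))\le\w(P)$.
\item[(b)] Let $h$ be a center, and let $P$ go from $h$ to $t$ with last edge $(b,t)$. If $\Lambda_h(t)$ has an entry $b$, then this entry has weight at most $\w(P)$. Otherwise all $\beta$ entries have weight at most $\w(P)$.
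\end{enumerate}
\end{invariant}
\begin{proof}
We use induction along the chain, and consider the last repair of $h$. Let $P$ go from $h$ to $t$ with last edge $(b,t)$; the case of in-labels is symmetric. All interior vertices of $P$ are in $W$. If $h$ is old, then a prefix of $P$ that ends outside $U$ has no vertex in $U$. Such a prefix is an admissible path of the same weight in the previous system, so the induction hypothesis applies to it.

We claim that $\w(\pi(u))$ is at most the weight of the prefix of $P$ up to $u$, for every $u\ne t$ on $P$. This is trivial for $u=h$, and it follows from (a) for the previous system if $u\in W\setminus D$. If $u\in D$, let $y$ be the last vertex before $u$ on $P$ that is not in $D$. The part of $P$ after $y$ and up to $u$ is a path in $G[D]$ of cost at most 1. The claim for $u$ then follows from the claim for $y$ and Lemma~\ref{lem:cheap}. Taking $u=b$ gives
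\begin{equation}\label{eq:cand}
\w(\pi(b,t))\le\w(P).
\end{equation}

If $O_h(t)$ was rewritten, then (a) follows from~\eqref{eq:cand}. If not, then $h$ is old and $t\notin U$, so (a) holds by induction.

If $h$ is new or $t\in U$, then (b) follows from~\eqref{eq:cand}. Otherwise the old list satisfies (b) for $P$. An entry $b$ in the new list is either an old entry or the candidate $\pi(b,t)$, so its weight is at most $\w(P)$. Suppose that the new list has no entry $b$. Then $\theta\le\w(P)$: this holds by induction if the old list had no entry $b$, and by~\eqref{eq:cand} if that entry was dropped. The entries present after the first step of the rewriting have weight at most $\theta$. Those added in the second step were preferred to $\pi(b,t)$. So all entries have weight at most $\w(P)$. \qed
\end{proof}

For each $s,t$ and each $b\in\Last(s,t)\setminus\{s\}$, fix a shortest path $P_{sbt}$ from $s$ to $t$ with last edge $(b,t)$, by a rule that depends only on $G$. These paths are used only in the analysis. For $d(s,t)<\infty$, let $B(s,t)$ consist of the vertices $b$ that occur in a key of weight $d(s,t)$ in $T(s,t)$, together with $s$ if $\w(s,t)=d(s,t)$. Let $X$ be the set of vertices that carry a center.

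\begin{lemma}\label{lem:cover}
Suppose that the interiors of all paths $P_{sbt}$ are guarded in every call in the chain of a system for $G$. Then for all $s\ne t$, the distance $d(s,t)$ is the minimum of $\w(s,t)$ and the least weight in $T(s,t)$. If it is finite, then $B(s,t)\subseteq\Last(s,t)$, and for each $b\in\Last(s,t)\setminus B(s,t)$ there is an $x\in X\setminus\{s,t\}$ with
\[
d(s,x)+d(x,t)=d(s,t),\qquad b\in\Last(x,t),\qquad |\Last(x,t)\cap B(s,t)|\ge\beta .
\]
In particular, such an $x$ has $|\Last(x,t)|>\beta$, and $B(s,t)=\Last(s,t)$ whenever $|B(s,t)|<\beta$.
\end{lemma}
\begin{proof}
A finite key with second component $b$ is the weight of a walk from $s$ to $t$ with last edge $(b,t)$. So no key has weight below $d(s,t)$, and $B(s,t)\subseteq\Last(s,t)$. Now let $b\in\Last(s,t)\setminus\{s\}$ and $P=P_{sbt}$. Recall that a call that removes a hub also creates a center at the same vertex. There are two cases.

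Suppose that no call in the chain created a center in $\inner(P)$. Then the base hub at $b$ is still present. Since $\inner(P)$ is guarded and avoids every set $Z_i$, the part of $P$ from $s$ to $b$ is admissible for this hub. By Invariant~\ref{inv:labels}(a), $T(s,t)$ has a key of weight $d(s,t)$ with second component $b$.

Otherwise, take the last call that created a center in $\inner(P)$, the earliest round $i$ of that call in which this happened, and such a center $x$ from round $i$. No later call removes $x$. The set $\inner(P)$ avoids $Z_i$ in this call, and it avoids all sets $Z_j$ in later calls. As it is guarded, the parts of $P$ before and after $x$ are both admissible for $x$. Thus $\w(I_x(s))=d(s,x)$ by Invariant~\ref{inv:labels}(a). By Invariant~\ref{inv:labels}(b), either $\Lambda_x(t)$ has an entry $b$ of weight $d(x,t)$, or all its entries have weight $d(x,t)$. In the first case $b\in B(s,t)$. In the second case the $\beta$ indices of the list lie in $\Last(x,t)\cap B(s,t)$, and $x$ has the stated properties. In both cases $T(s,t)$ has a key of weight $d(s,t)$. \qed
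\end{proof}

\subsection{The Schedule}\label{sec:schedule}

Let $G_k$ be the graph after update $k$, and let $K=\lceil\log(n/\beta)\rceil$. For $0\le j\le K$ and each multiple $k$ of $2^j$ we define a system $\cS_j(k)$. For $k\le0$ it is the system build$(G_0)$, made during preprocessing. For $k>0$, let
\[
\cS_K(k)=\mathrm{build}(G_k),\qquad \cS_j(k)=\mathrm{extend}(\cS_{j+1}(k'),G_k,U)\quad\text{for } j<K.
\]
Here $k'$ is the largest multiple of $2^{j+1}$ with $k'\le k-2^{j+1}$, and $U$ is the set of vertices updated after time $k'$ and up to time $k$. So $|U|<2^{j+2}$. Each call uses fresh randomness and its own copy of $G_k$.

The computation of $\cS_j(k)$ is spread evenly over updates $k,\ldots,k+2^j-1$. Its input $\cS_{j+1}(k')$ is ready in time, because $k'+2^{j+1}-1<k$. In particular, $\cS_0(k)$ is completed during update $k$.

\begin{lemma}\label{lem:structure}
Fix the sequence of updates. With $\tO(n^3)$ preprocessing time and $\tO(\beta n^2)$ time per update, we have after any given update, with high probability, a system for the current graph that satisfies the conclusion of Lemma~\ref{lem:cover} and has $|X|=\tO(n/\beta)$.
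\end{lemma}
\begin{proof}
We allot to each call the time in Lemma~\ref{lem:time}. One call is in progress at each level. At a level $j<K$ it has $\tO(2^j\beta n^2)$ steps spread over $2^j$ updates, and at level $K$ it has $\tO(n^3)$ steps spread over at least $n/\beta$ updates. This gives the update time.

The chain of $\cS_0(k)$ has at most $K+1$ calls. The at most $n^3$ paths $P_{sbt}$ of $G_k$ do not depend on the random choices. By Lemma~\ref{lem:guard} and a union bound, with high probability all calls in the chain are good and the interiors of these paths are guarded in each of them. Then the calls finish in their allotted time, Lemma~\ref{lem:cover} applies, and $|X|=\tO(n/\beta+\sum_{j<K}2^j)=\tO(n/\beta)$. \qed
\end{proof}

A successor search in $T(s,t)$ skips all keys with the same weight and the same second component. So we can read $d(s,t)$ and list $B(s,t)$ in time $\tO(1+|B(s,t)|)$, however many hubs report each vertex.

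\subsection{The Listing Procedure}\label{sec:list}

It remains to complete each $B(s,t)$ to $\Last(s,t)$. We run a second copy of the structure on the reverse graph. It gives sets $A(s,t)\subseteq\First(s,t)$, with equality whenever $|A(s,t)|<\beta$. Fix an integer $M$ with $1\le M\le\beta$. After each update we run Algorithm~\ref{alg:list} for every target $t$.

A pair with fewer than $M$ first edges is handled by a direct union. For the other pairs, Lemma~\ref{lem:cover} places every missing vertex in a large set $\Last(x,t)$ with $x\in X$. We keep only the first $M$ occurrences of each vertex $b$ in these sets, in reduced sets $\mathit{Rare}(x)$. If $b$ occurs again we move it to a set $F$ of frequent vertices, which are tested one by one against the distance matrix.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\STATE $H\leftarrow\emptyset$; $F\leftarrow\emptyset$; $\mathit{count}(b)\leftarrow0$ for all $b$
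\FOR{each $s\ne t$ with $d(s,t)<\infty$, in nondecreasing order of $d(s,t)$}
\STATE $S(s)\leftarrow B(s,t)$
\IF{$|A(s,t)|<M$}
\STATE add $S(a)$ to $S(s)$ for each $a\in A(s,t)\setminus\{t\}$ \label{st:easy}
\ELSIF{$|B(s,t)|\ge\beta$}
\STATE add to $S(s)$ each $b\in F$ with $d(s,b)+\w(b,t)=d(s,t)$ \label{st:freq}
\STATE add $\mathit{Rare}(x)$ to $S(s)$ for each $x\in H$ with $d(s,x)+d(x,t)=d(s,t)$ \label{st:rare}
\ENDIF
\IF{$s\in X$ and $|S(s)|>\beta$}
\STATE add $s$ to $H$; increment $\mathit{count}(b)$ for each $b\in S(s)$
\STATE $\mathit{Rare}(s)\leftarrow\{b\in S(s):\mathit{count}(b)\le M\}$; add the rest of $S(s)$ to $F$
\ENDIF
\ENDFOR
\end{algorithmic}
\caption{list$(t)$}
\label{alg:list}
\end{algorithm}

In the next two lemmas we assume that both copies of the structure satisfy the conclusion of Lemma~\ref{lem:structure}.

\begin{lemma}\label{lem:list-corr}
Algorithm~\ref{alg:list} computes $S(s)=\Last(s,t)$ for every $s$ that it processes.
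\end{lemma}
\begin{proof}
We use induction in the order of processing. Weights are positive, so every interior vertex of a shortest path from $s$ to $t$ is processed before $s$. By~\eqref{eq:sub}, everything added to $S(s)$ lies in $\Last(s,t)$. We must show that nothing is missed.

If $|A(s,t)|<M\le\beta$, then $A(s,t)=\First(s,t)$. Step~\ref{st:easy} then finds the last edge of every shortest path with at least two edges, and $B(s,t)$ accounts for the single edge $(s,t)$. If $|B(s,t)|<\beta$, then $B(s,t)=\Last(s,t)$. In the remaining case let $b\in\Last(s,t)\setminus B(s,t)$, and take $x$ from Lemma~\ref{lem:cover}. When $x$ was processed it was put into $H$, and $b$ was put into $\mathit{Rare}(x)$ or $F$. So $b$ is found in Step~\ref{st:rare} or in Step~\ref{st:freq}. \qed
\end{proof}

\begin{lemma}\label{lem:list-time}
The calls list$(t)$ for all $t$ take total time
\[
\tO\Big(Mn\vstar+\frac{n\vstar}{\beta M}\cdot\min\Big\{n,\frac{\vstar}{M}\Big\}\Big).
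\]
The second term can be omitted if no pair reaches Step~\ref{st:freq}.
\end{lemma}
\begin{proof}
By~\eqref{eq:size}, it takes $\tO(n\vstar)$ time to sort the sources, to read all sets $A(s,t)$ and $B(s,t)$, and to maintain $H$, $F$ and the reduced sets. Step~\ref{st:easy} merges fewer than $M$ subsets of $\Last(s,t)$. Step~\ref{st:rare} also merges subsets of $\Last(s,t)$, and each vertex lies in at most $M$ of them. So all merging takes time $\tO(M\sum_{s,t}|\Last(s,t)|)=\tO(Mn\vstar)$.

It remains to count the distance tests in Steps~\ref{st:freq} and~\ref{st:rare}. Let $H_t$ and $F_t$ be the final sets in list$(t)$, and let $N_t=\sum_{x\in X}|\Last(x,t)|$. Then $|H_t|\le N_t/\beta\le N_t/M$ and $|F_t|\le N_t/M$. A source $s$ that reaches these steps has $|\First(s,t)|\ge M$. By~\eqref{eq:size} there are at most $\min\{n,\vstar/M\}$ such sources for each $t$, and each makes at most $2N_t/M$ tests. Finally, $\sum_tN_t\le|X|\,\vstar=\tO(n\vstar/\beta)$, again by~\eqref{eq:size}. \qed
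\end{proof}

\subsection{Complexity of the Fully Dynamic Algorithm}

The sets $\Last(s,t)$ are the adjacency lists of the SP dags. The path counts and the BC scores take $O(n\vstar)$ further time. By Lemmas~\ref{lem:structure} and~\ref{lem:list-time}, an update takes time
\begin{equation}\label{eq:total}
\tO\Big(\beta n^2+Mn\vstar+\frac{n\vstar}{\beta M}\cdot\min\Big\{n,\frac{\vstar}{M}\Big\}\Big).
\end{equation}
The parameter $\vstar$ entered only through~\eqref{eq:size} for the current graph. If a choice below gives $\beta\ge n$, then the claimed bound is $\Omega(n^3)$, and we run Brandes' algorithm instead.

For Theorem~\ref{th:main}(i), let
\[
M=\big\lceil\min\{n^{1/4},\,(n^2/\vstar)^{1/3}\}\big\rceil,\qquad \beta=\lceil M\vstar/n\rceil\ \ge M.
\]
The first term of~\eqref{eq:total} is $O(Mn\vstar)$, and the third is at most $\min\{n^3/M^2,\ n^2\vstar/M^3\}$. We have $M^3\ge n^2/\vstar$ or $M^4\ge n$, so this minimum is at most $Mn\vstar$. The update time is therefore $\tO(Mn\vstar)$, which is the claimed bound. For Theorem~\ref{th:main}(ii), let $\beta=M=\lceil n^{1/3}\rceil$. Each term of~\eqref{eq:total} is then $O(n^{4/3}\vstar)$.

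For Theorem~\ref{th:deg}(i), let $\beta=\Delta$. No set $\Last(x,t)$ has more than $\beta$ elements, so Lemma~\ref{lem:cover} gives $B(s,t)=\Last(s,t)$ for all pairs. The dags have $O(n^2\Delta)$ edges in total, and we read them off directly. For Theorem~\ref{th:deg}(ii), let $\beta=M=\Delta+1$. Every pair has $|A(s,t)|<M$ or $|B(s,t)|<\beta$, so no pair reaches Step~\ref{st:freq}, and the time is $\tO(n\vstar\Delta)$. Corollary~\ref{cor:geo} follows because $|\Last(s,t)|\le\sigma_{st}$.

So far the sequence of updates was fixed. We report every adjacency list in sorted order, so the correct output is a function of the graph alone. Fix the random choices of an adversary who sees the outputs. Until our first error, this adversary issues the same updates as it would against an exact algorithm, and that sequence is fixed. A union bound over its updates, with $C$ large enough, completes the proofs of Theorems~\ref{th:main} and~\ref{th:deg}.

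\section{Discussion}

We have shown that all shortest paths and all BC scores can be maintained under arbitrary vertex updates with a worst-case bound that is at most linear in $\vstar$. A hub system occupies $\tO(n^3)$ space. With $\beta=1$, Lemma~\ref{lem:structure} by itself maintains the distances of an arbitrary graph in worst-case time $\tO(n^2)$.

We have not settled whether worst-case time $\tO(n\vstar)$ is possible on all graphs. With $\beta=\lceil\vstar/n\rceil$ the hub system already fits within this bound, and it finds $\Last(s,t)$ whenever that set has at most $\beta$ elements. The loss comes from the pairs whose sets are much larger than the average. We also leave open whether randomization can be avoided.

\appendix
\section{Deferred Proofs}

\subsection{Proof of Lemma~\ref{lem:cheap}}\label{app:cheap}

We run a Dijkstra-like search in which a vertex may be reached many times, each time at a lower cost. A vertex passes small improvements to a few of its neighbors, and larger improvements to more of them. This lazy scanning and its charging argument adapt an idea of Probst Gutenberg, Vassilevska Williams and Wein~\cite{PVW20} for incremental shortest paths.

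\head{The Search.}
Delete the vertices with $p(v)>1$, and give each remaining vertex the integer cost $c(v)=\lfloor kp(v)\rfloor+1\le k+1$. A path with $p(P)\le1$ has $c(P)\le2k$. Let $R$ be the least power of two with $R\ge k$, and let $J=2k+4k\log R+R$.

An \emph{offer} to $v$ has a \emph{time} $\theta$, an integer \emph{level}, and a walk that ends at $v$, stored by back pointers. The walk has value at most $\theta$, and the level is its $c$-cost without its last vertex. Initially, each $v$ with $f(v)<\infty$ is offered the trivial walk, at time $f(v)$ and level 0. Offers are processed in order of time. Each vertex has a level $\lambda(v)$, initially $\infty$. It \emph{accepts} an offer whose level is at most $J$ and below $\lambda(v)$, and then it takes that level and holds that walk.

For a vertex $u$ of finite level, let $j(u)=\lambda(u)+c(u)$. When $u$ \emph{sends} an offer to an out-neighbor $v$ at time $\theta$, it extends its walk by $(u,v)$, and the offer has time $\theta+\w(u,v)$ and level $j(u)$.

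We now say when offers are sent. Order the out-neighbors of $u$ by $\w(u,\cdot)$, breaking ties in a fixed way. For each \emph{scale} $r\in\{1,2,4,\ldots,R\}$ let $\phi_r(u)=r\lfloor j(u)/r\rfloor$. An \emph{$r$-epoch} of $u$ is a maximal period during which $\phi_r(u)$ is constant. An out-neighbor $v$ is \emph{$r$-alive} if $\lambda(v)>\phi_r(u)$. Let $N_R(u)$ be the list of all out-neighbors. For $r<R$, let $N_r(u)$ consist of the first $r$ members of $N_{2r}(u)$ that are $r$-alive, or of all such members if there are fewer. These lists are brought up to date after every accepted offer. In each $r$-epoch, $u$ sends one offer to each vertex that appears in $N_r(u)$, as soon as it appears.

The output $Q_v$ is the walk of the first offer that $v$ accepts, with its cycles removed. Since $R<2k$, we have $p(Q_v)\le(J+k+1)/k\le4\log k+10$.

\head{Running Time.}
An $r$-epoch lies within one $2r$-epoch, and an $r$-alive vertex is $2r$-alive. By downward induction on $r$, the following hold within an $r$-epoch. A vertex leaves $N_r(u)$ only when it ceases to be $r$-alive, which is permanent for the epoch, and vertices enter $N_r(u)$ in increasing order. So we can maintain $N_r(u)$ by a single forward scan of the linked list $N_{2r}(u)$ per $r$-epoch. To detect departures, each $v$ keeps its memberships in a heap keyed by $\phi_r(u)$.

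Fix $u$, and let $E_r$ be the total number of vertices scanned at scale $r$. There are $O(J/r)$ $r$-epochs, so $E_R=O(J)$. For $r<R$, a vertex scanned in an $r$-epoch either is one of the at most $2r$ members of $N_{2r}(u)$ at the start of the epoch, or entered $N_{2r}(u)$ during it. Hence $E_r\le E_{2r}+O(J)$. The number of scans and offers for $u$ is thus $O(J(1+\log k)^2)$, and the whole search takes time $\tO(k^2)$.

\head{Correctness.}
Let $P=\langle u_1,\ldots,u_g\rangle$ have finite value and $p(P)\le1$. Let $\theta_i$ be the value of its prefix up to $u_i$. Let $\lambda_i$ denote the levels once all offers of time at most $\theta_i$ have been processed. It suffices to show that $\lambda_g(u_g)<\infty$, for then $u_g$ has accepted a walk of value at most $\theta_g$. Define
\[
y_1=0,\qquad z_i=y_i+c(u_i),\qquad y_{i+1}=\max\{z_i,\lambda_{i+1}(u_{i+1})\},\qquad e_i=y_{i+1}-z_i .
\]
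Then $\lambda_i(u_i)\le y_i$ for all $i$. We prove by induction that $e_1+\cdots+e_i\le4k\log R$ for all $i<g$, which shows that $y_g$ is finite.

By the induction hypothesis, $z_i\le J-R$. Consider the state of $u_i$ at time $\theta_i$, and write $j=j(u_i)\le z_i$ and $N_r=N_r(u_i)$. Every member of $N_r$ has been sent an offer in the current $r$-epoch, and the level of that offer is below $j+r\le J$. Therefore
\begin{equation}\label{eq:offer}
\lambda_{i+1}(v)<j+r\quad\text{ for every } v\in N_r \text{ with } \w(u_i,v)\le\w(u_i,u_{i+1}).
\end{equation}

Suppose that $e_i>0$. Then $\lambda_i(u_{i+1})\ge\lambda_{i+1}(u_{i+1})=y_{i+1}>j$. So $u_{i+1}$ is alive at every scale, and by~\eqref{eq:offer} it is not in $N_1$. Choose a scale $r<R$ with $u_{i+1}\in N_{2r}\setminus N_r$. By~\eqref{eq:offer} we have $y_{i+1}<j+2r$, and so $e_i<2r$. The list $N_r$ has exactly $r$ members, and they all precede $u_{i+1}$. Each member $v$ is $r$-alive and satisfies~\eqref{eq:offer}, which gives
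\begin{equation}\label{eq:window}
\lambda_i(v)>j-r>y_{i+1}-3r\qquad\text{and}\qquad\lambda_{i+1}(v)<z_i+r .
\end{equation}
Charge $e_i/r$ to the pair $(v,r)$ for each $v\in N_r$.

Fix a pair $(v,r)$, and let $a\le a'$ be the first and last indices that have charged it so far. If $a=a'$, its charge is below 2. Otherwise, since levels never increase, \eqref{eq:window} gives
\[
y_{a'+1}-3r<\lambda_{a'}(v)\le\lambda_{a+1}(v)<z_a+r .
\]
So $e_a+\cdots+e_{a'}\le y_{a'+1}-z_a<4r$, and the charge is below 4. There are at most $k\log R$ pairs. Hence $e_1+\cdots+e_i\le4k\log R$, which completes the induction. \qed

\subsection{Proof of Theorem~\ref{th:lb}}

A positive BC score can signal a triangle~\cite{AGV15}. We use updates to try each choice of a fourth vertex, as is done for other dynamic problems in~\cite{JX22}.

Let $H$ be an undirected graph on $N$ vertices. Partition its vertices into $O(N/k)$ blocks of size at most $k=\Theta(N^\gamma)$. For each block we build a digraph on $\Theta(N)$ vertices. It has a copy $Y$ of the block, two copies $S$ and $T$ of $V(H)$, and two further vertices $z_1$ and $z_2$. For $s\in S$, $y\in Y$ and $t\in T$ it has the following edges:
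\begin{itemize}
\item $(s,y)$ and $(y,t)$, of weight 2, whenever the two ends are adjacent in $H$;
\item $(s,t)$, of weight 3, whenever $s$ and $t$ are equal or nonadjacent in $H$;
\item $(s,z_1)$, $(z_1,t)$, $(s,z_2)$ and $(z_2,t)$, of weight 1.
\end{itemize}
In this digraph and all its subgraphs, the SP dags have in-degree at most $k+3$, and $\vstar=O(Nk)$.

For each vertex $z$ of $H$ we make two decremental updates. The first deletes $(s,z_1)$ for every neighbor $s$ of $z$, and the second deletes $(z_2,t)$ for every neighbor $t$ of $z$. Now $d(s,t)\le3$ unless $s$, $t$ and $z$ form a triangle in $H$, in which case every path from $s$ to $t$ passes through $Y$ and has weight 4. So a neighbor $y\in Y$ of $z$ has $BC(y)>0$ exactly when $y$ and $z$ lie in a common 4-clique.

We read these scores and then restore the digraph. A fully dynamic algorithm does this with two more updates. For a decremental algorithm with a worst-case bound, we undo its changes to memory, as in~\cite{AV14}. Assume, without loss of generality, that $\epsilon\le1/2$. Over all blocks and all $z$, we decide whether $H$ has a 4-clique in time
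\[
O\Big(N^3+\frac Nk\Big((N^3k)^{1-\epsilon}+N\,(N^2k)^{1-\epsilon}\Big)\Big)=O(N^{4-2\epsilon}),
\]
contrary to the hypothesis. \qed

\end{document}
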